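\documentclass{amsart}
\usepackage{amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\V}{\mathbb V}
\newcommand{\cE}{\mathcal E}
\newcommand{\mm}{\mathfrak m}
\newcommand{\qq}{\mathfrak q}
\newcommand{\sfd}{\mathsf d}
\newcommand{\sfP}{\mathsf P}
\newcommand{\sfH}{\mathsf H}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\Leb}{\mathscr L^1}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Geo}{\operatorname{Geo}}
\newcommand{\BE}{\mathrm{BE}}
\newcommand{\CD}{\mathrm{CD}}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\Loc}{\mathrm{Loc}}
\newcommand{\Seg}{\mathrm{S}}

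\begin{document}

\title[Bakry--\'Emery bounds, $L^p$ transport and localization]
{Bakry--\'Emery curvature bounds, $L^p$ optimal transport and localization in infinite dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ambrosio, Gigli and Savar\'e showed that the Bakry--\'Emery condition $\BE(K,\infty)$ for a strongly local Dirichlet form makes the entropy $K$-convex along quadratic optimal transport. Under the same structural assumptions, we prove that the entropy is $K$-convex along optimal transport for every exponent $p\in[1,\infty]$, and that the space admits needle decompositions. Neither a dimension bound nor local compactness is required, and the constant $K$ may be replaced by any Borel function bounded from below.

On an $\RCD$ space, each of these conclusions is equivalent to the Bakry--\'Emery inequality. As applications, we solve the Monge problem for the distance cost in $\RCD(K,\infty)$ spaces and obtain the sharp isoperimetric inequality under a diameter bound.
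\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

On a weighted Riemannian manifold, a lower Ricci bound can be expressed by Bochner's inequality, by convexity of the entropy along optimal transport, or by log-concavity of the volume along the geodesics of a needle decomposition. The quadratic cost has no privileged role in this picture. For nonsmooth spaces without a dimension bound, the fundamental link is the theorem of Ambrosio, Gigli and Savar\'e \cite{AGS15}, which concerns the quadratic cost. In this paper we extend that theorem to all exponents and to needle decompositions. We first describe the three conditions involved.

\medskip
\emph{The Bakry--\'Emery condition $\BE(k,\infty)$.}
Let $X$ be a Polish space with a Borel measure $\mm$ of full support. Let $\cE$ be a strongly local symmetric Dirichlet form in $L^2(\mm)$, with domain $\V$, generator $\Delta$ and semigroup $\sfP_t$. Our structural assumptions are those of \cite{AGS15}:
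\begin{itemize}
\item[(A)] $(X,\mm,\cE)$ is an Energy measure space \cite[Definition 3.6]{AGS15}; in particular, the intrinsic distance $\sfd=\sfd_\cE$ is complete and induces the topology. Every $f\in\V$ with $\Gamma(f)\le1$ has a continuous representative, and $\mm(B_r(x_0))\le Me^{cr^2}$ for some $x_0,M,c$.
\end{itemize}
For a finite measure and a mass preserving semigroup, this is hypothesis (i) of \cite[Theorem 1.1]{AGS15}.

Let $k:X\to\R$ be Borel and bounded from below. We say that $\BE(k,\infty)$ holds if $\cE$ has a carr\'e du champ $\Gamma$ and
\begin{equation}\label{BE}
\frac12\int\Gamma(f)\Delta\varphi\dd\mm-\int\Gamma(f,\Delta f)\varphi\dd\mm\ge\int k\,\Gamma(f)\varphi\dd\mm
\end{equation}
whenever $f,\varphi\in D(\Delta)$, $\Delta f\in\V$, $\varphi\ge0$ and $\varphi,\Delta\varphi\in L^\infty(\mm)$. For constant $k=K$ this is the condition of \cite{AGS15}, where it is proved that (A) and $\BE(K,\infty)$ make $(X,\sfd,\mm)$ an $\RCD(K,\infty)$ space.

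\medskip
\emph{Convexity for the cost $\sfd^p$: the condition $\CD_p(k,\infty)$.}
Let $\Geo(X)$ be the space of constant speed minimizing geodesics $\gamma:[0,1]\to X$. Write $\ell=\ell(\gamma)$ for the length and $e_t(\gamma)=\gamma_t$. Set $\Ent(\rho\mm)=\int\rho\log\rho\dd\mm$ and $G(s,t)=(s\wedge t)(1-s\vee t)$.

For $p\in[1,\infty]$, we say that $\CD_p(k,\infty)$ holds if the following is true. Given probability measures $\mu_0,\mu_1$ with bounded support and finite entropy, there is a probability measure $\pi$ on $\Geo(X)$ such that $(e_0,e_1)_\sharp\pi$ is a $W_p$-optimal coupling of $\mu_0,\mu_1$, and the measures $\mu_t=(e_t)_\sharp\pi$ satisfy
\begin{equation}\label{CD}
\Ent(\mu_t)\le(1-t)\Ent(\mu_0)+t\Ent(\mu_1)-\int_0^1G(s,t)\int k(\gamma_s)\ell^2\dd\pi\dd s
\end{equation}
for all $t\in[0,1]$. For $k=K$ the last integral equals $\frac K2t(1-t)\int\ell^2\dd\pi$, so $p=2$ gives the Lott--Sturm--Villani condition.

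\medskip
\emph{Needle decompositions: the condition $\Loc(k)$.}
Let $u:X\to\R$ be $1$-Lipschitz. A \emph{$u$-segment} is a $1$-Lipschitz curve $\zeta:I_\zeta\to X$, defined on a nonempty open interval, with $u(\zeta(r))=r$. It is automatically an isometric embedding. The $u$-segments form a standard Borel space $\mathcal S_u$.

Let $f\in L^1(\mm)$ be nonzero, with $\int f\dd\mm=0$ and $\int|f|\,\sfd(x_0,\cdot)\dd\mm<\infty$, and let $u$ maximize $\int uf\dd\mm$ among $1$-Lipschitz functions. We say that $\Loc(k)$ holds if, for all such $f$ and $u$, there are a Borel set $T$, a Borel map $Z:T\to\mathcal S_u$, a probability measure $\qq$ on $\mathcal S_u$ and a measurable family $\mm_\zeta=\zeta_\sharp(e^{-V_\zeta}\Leb)$ such that:
\begin{itemize}
\item[(L1)] $f=0$ a.e. outside $T$, $\mm|_T=\int\mm_\zeta\dd\qq(\zeta)$, and $\mm_\zeta$ is concentrated on $Z^{-1}(\zeta)$ for $\qq$-a.e. $\zeta$;
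\item[(L2)] $\int f\dd\mm_\zeta=0$ for $\qq$-a.e. $\zeta$;
\item[(L3)] $V_\zeta''\ge k\circ\zeta$ in $\mathscr D'(I_\zeta)$ for $\qq$-a.e. $\zeta$.
\end{itemize}

\medskip
\emph{Earlier results.}
The equivalence theorem of \cite{AGS15} was extended to finite dimension in \cite{EKS,AMS}. Braun, Habermann and Sturm \cite{BHS}, building on \cite{Sturm15}, extended it to lower semicontinuous functions $k$ on $\RCD(K,\infty)$ spaces. Picerni \cite{Picerni} recently showed that the volume growth bound is redundant in the Eulerian definition of these spaces. In these works, convexity of the entropy refers to $p=2$. Savar\'e \cite{Savare} proved that the heat flow contracts every $W_p$, but for $p\ne2$ it is not the $W_p$-gradient flow of the entropy.

Needle decompositions were constructed by Klartag \cite{Klartag} on manifolds, and by Cavalletti and Mondino \cite{CMo} on essentially nonbranching $\CD(K,N)$ spaces with $N<\infty$. Cavalletti and Milman \cite{CMi} showed how to pass from needles back to quadratic transport. Their method was used in \cite{ACCMS} to prove that, for $N<\infty$ and under nonbranching assumptions, the curvature-dimension condition does not depend on $p\in(1,\infty)$. See \cite{Kell} for the conditions $\CD_p$, and \cite{CGS} for $p=1$.

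These arguments start from the measure contraction property, which has no counterpart for $N=\infty$. Its basic consequence, that the rays of an arbitrary $1$-Lipschitz function carry absolutely continuous conditional measures, is in fact false. For a centered nondegenerate Gaussian measure on an infinite-dimensional Hilbert space, with covariance eigenvalues $\lambda_i$, one has $n^{-1}\sum_{i\le n}x_i^2/\lambda_i\to1$ almost everywhere. Thus a set of full measure meets each ray of $u(x)=|x|$ in at most one point. The Monge problem in Wiener space was solved in \cite{CavW} with the help of finite-dimensional projections. We know of no earlier localization theorem for general $\RCD(K,\infty)$ spaces.

\medskip
\emph{From $\BE(k,\infty)$ to all exponents and to needles.}

\begin{theorem}[Main result]\label{main}
Assume \textup{(A)}, and let $k:X\to\R$ be Borel and bounded from below. If $\BE(k,\infty)$ holds, then $(X,\sfd_\cE,\mm)$ satisfies $\CD_p(k,\infty)$ for every $p\in[1,\infty]$, and it satisfies $\Loc(k)$.
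\end{theorem}

Each of these conclusions recovers the curvature bound exactly.

\begin{theorem}[Equivalence]\label{equiv}
Let $(X,\sfd,\mm)$ be an $\RCD(K,\infty)$ space for some $K\in\R$, and let $k:X\to\R$ be Borel and bounded from below. The following are equivalent:
\begin{itemize}
\item[(i)] $\BE(k,\infty)$;
\item[(ii)] $\CD_p(k,\infty)$ for every $p\in[1,\infty]$;
\item[(iii)] $\CD_p(k,\infty)$ for some $p\in[1,\infty]$;
\item[(iv)] $\Loc(k)$.
\end{itemize}
\end{theorem}

The principal new assertions, namely the range $p\ne2$ and localization, already concern constant $k$. For $p=2$ the theorem removes the semicontinuity assumption of \cite{BHS}. This is a real extension: on a weighted line, the best bound $k$ can be the indicator of a Cantor set of positive measure. We use the case $p=2$, $k=K$ of \cite{AGS15} as an input, and we do not treat functions $k$ that are unbounded from below.

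Two arguments replace the measure contraction property. First, we cut a $W_p$-optimal coupling into thin cells, according to the values of its two potentials, and move each cell by quadratic transport. The extra cost is of second order in the width of the cells. This limits their overlap and produces an absolutely continuous $W_p$-interpolation. Second, we show that such an interpolation generates its own needles, with explicit densities given by the one-dimensional area formula.

The second argument borrows three ideas from \cite{CMi,ACCMS}: slicing by the level sets of an intermediate potential, using the signed distance from these sets, and differentiating the potentials in time. The fact that suitable motions along rays are optimal for the quadratic cost is due to Cavalletti \cite{CavM}. Our order of deduction is the reverse of the finite-dimensional one: we treat $1<p<\infty$ first, and obtain localization by letting $p\downarrow1$.

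\medskip
\emph{Plan of the paper.}
Section \ref{sec2} collects the facts we need about quadratic transport and introduces an auxiliary condition $\Seg(k)$ on families of segments. Section \ref{sec3} derives $\Seg(k)$ from $\BE(k,\infty)$. Section \ref{sec4}, the core of the paper, deals with the cost $\sfd^p$. The proof of the equivalence is completed in Section \ref{sec5}, and Section \ref{sec6} contains two applications.

\section{Plans and segments}\label{sec2}

\subsection{Notation and known results}

From now on $(X,\sfd,\mm)$ is an $\RCD(K,\infty)$ space with full support, $\cE$ is twice its Cheeger energy, and $k\ge K$. By \cite[Theorems 3.17 and 4.17]{AGS15}, this is the situation under the hypotheses of Theorem \ref{main}. It therefore suffices to prove Theorem \ref{equiv}. None of the plans or decompositions constructed for (ii) and (iv) depends on $k$. By monotone convergence we may replace $k$ with $k\wedge n$, so \emph{we assume that $k$ is bounded}.

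We write $|\nabla f|=\Gamma(f)^{1/2}$ and $\sfH_t(\rho\mm)=(\sfP_t\rho)\mm$. We use the following known facts.

\begin{itemize}
\item[(R1)] (See \cite{AGS14,AGS15,DS}.) $X$ is a length space, $\sfP_t$ preserves mass, and $\Gamma(\sfP_tf)\le e^{-2Kt}\sfP_t\Gamma(f)$. The map $\sfH_t$ is $e^{-Kt}$-Lipschitz for $W_2$, and
\[
\frac{\mathrm d^+}{\mathrm dt}\frac12W_2^2(\sfH_t\mu,\nu)+\frac K2W_2^2(\sfH_t\mu,\nu)\le\Ent(\nu)-\Ent(\sfH_t\mu).
\]
The entropy is $K$-convex along every $W_2$-geodesic and is $W_2$-lower semicontinuous. On a $W_2$-bounded set it is bounded from below, and its sublevels there have weakly precompact densities in $L^1(\mm)$.

\item[(R2)] (Rajala--Sturm \cite{RS}.) Between absolutely continuous measures in $\mathscr P_2(X)$ there is a unique $W_2$-optimal measure on $\Geo(X)$. It is induced by a map from the initial point.

\item[(R3)] (Gigli \cite{Gigli}, existence of plans representing gradients.) Let $f\in\V$, and let $\mu$ be a probability measure with bounded density and bounded support. Put $A=\int\Gamma(f)\dd\mu$. There are probability measures $\nu^\eps$ with uniformly bounded densities such that, as $\eps\downarrow0$,
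\[
W_2^2(\mu,\nu^\eps)\le\eps^2(A+o(1)),\qquad\int f\dd(\nu^\eps-\mu)=\eps(A+o(1)).
\]

\item[(R4)] (Savar\'e \cite{Savare}.) If $\psi\in D(\Delta)\cap L^\infty$, $\Gamma(\psi)\in L^\infty$ and $\Delta\psi\in\V$, then $\Gamma(\psi)\in\V$. These hypotheses hold for $\psi=\sfP_tf$ with $t>0$ and $f\in L^2\cap L^\infty$.
\end{itemize}

Let $w$ be bounded and measurable on an open interval. We call $y\in L^1_{\rm loc}$ \emph{$w$-convex} if $y''\ge w$ in distributions. By mollification, this is equivalent to
\begin{equation}\label{three}
y(s)\le(1-\lambda)y(t_0)+\lambda y(t_1)-(t_1-t_0)^2\int_0^1G(r,\lambda)\,w\bigl(t_0+r(t_1-t_0)\bigr)\dd r
\end{equation}
for a.e. $t_0<s<t_1$, where $\lambda=(s-t_0)/(t_1-t_0)$. Such a function has a locally Lipschitz representative, which is bounded from below if the interval is bounded.

A \emph{plan} is a finite Borel measure $\pi$ on $\Geo(X)$. It is \emph{bounded} if its curves lie in a fixed ball, and \emph{$p$-optimal} if its endpoint coupling is optimal for $W_p$. We write $\mu_t=(e_t)_\sharp\pi$. When $\mu_t=\rho_t\mm$ for all $t$, we choose $\rho$ jointly Borel and set
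\[
y_t(\gamma)=\log\rho_t(\gamma_t).
\]

\begin{lemma}\label{lusin}
Let the plan $\pi$ be a countable sum of bounded plans, each satisfying $\sup_t\Ent(\mu_t)<\infty$. If $F$ is a Borel map from $X$ to a separable metric space, then $F(\gamma_t)\to F(\gamma_i)$ in $\pi$-measure as $t\to i\in\{0,1\}$.
\end{lemma}

\begin{proof}
It suffices to treat one summand. Its densities are equi-integrable on a ball. Lusin's theorem gives a compact set on which $F$ is uniformly continuous and whose complement has small $\mu_t$-measure, uniformly in $t$.
\end{proof}

\subsection{Monotone plans for the quadratic cost}

We call a plan \emph{monotone} if its endpoint coupling is concentrated on a $\sfd^2$-cyclically monotone set. The next statement is a standard consequence of (R1) and (R2).

\begin{proposition}\label{quad}
Let $\pi$ be monotone, with $\mu_0,\mu_1\ll\mm$. For each $t\in[0,1]$ we have $\mu_t\ll\mm$, the map $e_t$ is injective on a set of full $\pi$-measure, and
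\begin{equation}\label{pointK}
y_t\le(1-t)y_0+ty_1-\tfrac K2t(1-t)\ell^2\qquad\pi\text{-a.e.}
\end{equation}
Restricting $\pi$ to a Borel set does not change $y_t$ on that set. Moreover, $\pi$ is a countable sum of restrictions that are bounded plans with $\sup_t\|\rho_t\|_\infty<\infty$.
\end{proposition}

\begin{proof}
Restrict $\pi$ to the curves in $B_n(x_0)$ with $y_0,y_1\le n$. This restriction is $2$-optimal, so its marginals have finite entropy. Apply (R2) to its portions over $[t,1]$ and, with time reversed, over $[0,t]$. This shows that $\gamma_t$ determines $\gamma$. Letting $n\to\infty$ gives absolute continuity and injectivity, and injectivity gives the assertion about restrictions.

Now $K$-convexity of the entropy, applied to restrictions, is the integral of \eqref{pointK} over an arbitrary bounded set on which $y_0,y_t,y_1$ are bounded. This proves \eqref{pointK}, and the last assertion follows from it.
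\end{proof}

\subsection{Diffuse families of segments}

Fix a $1$-Lipschitz function $u$. A finite measure $P$ on $\mathcal S_u$ is \emph{diffuse} if
\begin{equation}\label{sweep}
\int\!\!\int_{I_\zeta}\delta_{\zeta(r)}\dd r\dd P(\zeta)=\sigma\mm
\end{equation}
for some density $\sigma$. This density is finite a.e., since the left side is finite on each set $\{|u|\le n\}$. ``Almost every $(\zeta,r)$'' refers to $P\otimes\Leb$.

\begin{lemma}[Diffuse segments do not branch]\label{branch}
\textup{(i)} If $P$ is diffuse and $h\in\R$, there is a Borel map $S_h:X\to X$ such that $\zeta(r+h)=S_h(\zeta(r))$ for a.e. $(\zeta,r)$ with $r,r+h\in I_\zeta$.

\textup{(ii)} Let $\zeta,\zeta'$ be random $u$-segments with diffuse laws. Almost surely, if they agree on a nonempty open interval, then they agree on $I_\zeta\cap I_{\zeta'}$.
\end{lemma}

\begin{proof}
For $r$ in a bounded interval and $r,r+h\in I_\zeta$, consider the geodesics $\lambda\mapsto\zeta(r+\lambda h)$. The image of $P\otimes\Leb$ is a plan with absolutely continuous marginals, which we call a \emph{translation plan}. It is monotone, because
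\[
\sfd^2(x,z)\ge2h\bigl(u(z)-u(x)\bigr)-h^2\qquad\text{for all }x,z,
\]
with equality at the endpoints of these geodesics. Proposition \ref{quad} gives (i).

For (ii), apply (i) to the sum of the two laws and to all rational $h$. Almost surely, an interval of agreement contains a point $r$ at which all the resulting identities hold for both segments. The conclusion follows by continuity.
\end{proof}

Suppose that the segments of a diffuse $P$ have a common domain. By Lemma \ref{branch}(i), there is a Borel map $F$ with $F(\zeta(r))=\zeta$ for a.e. $(\zeta,r)$. Consequently, restricting $P$ does not change $\sigma\circ\zeta$, and we have the disintegration
\begin{equation}\label{disint}
\mm|_{\{\sigma>0\}}=\int\zeta_\sharp(e^{-V_\zeta}\Leb)\dd P(\zeta),\qquad V_\zeta=\log\sigma\circ\zeta.
\end{equation}

\begin{definition}
We say that $\Seg(k)$ holds if, for every $1$-Lipschitz $u$ and every diffuse $P$ whose segments have a common bounded domain, $\log\sigma\circ\zeta$ is $(k\circ\zeta)$-convex for $P$-a.e. $\zeta$.
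\end{definition}

\begin{remark}\label{domains}
Condition $\Seg(k)$ gives the same conclusion whenever the domain is a Borel function of the point, that is, $I_\zeta=I(\zeta(r))$ for a.e. $(\zeta,r)$. Indeed, for rational $a<b$, keep the segments with $I_\zeta\supset[a,b]$ and cut them down to $(a,b)$. This replaces $\sigma$ by its restriction to $\{x:I(x)\supset[a,b],\ a<u(x)<b\}$.
\end{remark}

\section{Action estimate for a measurable curvature bound}\label{sec3}

We adapt the action estimates of \cite{DS} and \cite[Section 4.3]{AGS15}. The variation is performed along a geodesic with bounded densities, and this is why no continuity of $k$ is needed.

\begin{proposition}\label{action}
Assume $\BE(k,\infty)$. Let $\pi$ be a bounded $2$-optimal probability plan with $\sup_s\|\rho_s\|_\infty<\infty$. For every nonnegative $g\in C^2_c(0,1)$,
\begin{equation}\label{weakconv}
\int_0^1g''(s)\Ent(\mu_s)\dd s\ge\int_0^1g(s)\int k(\gamma_s)\ell^2\dd\pi\dd s.
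\end{equation}
\end{proposition}

\begin{proof}
After adding a small multiple of $s^2(1-s)^2$, we may suppose that $g>0$ on $(0,1)$ and $g=g'=0$ at the endpoints. Put $W^2=\int\ell^2\dd\pi$. Choose a nonnegative Lipschitz Kantorovich potential $\phi_0$ with bounded support, and let $\phi_s$ be its Hopf--Lax evolution. Thus
\[
\partial_s\phi_s+\tfrac12\Gamma(\phi_s)\le0,\qquad\int\phi_1\dd\mu_1-\int\phi_0\dd\mu_0=\tfrac12W^2.
\]
Since $|\nabla\psi|$ is an upper gradient along $\pi$, the curve $s\mapsto\rho_s$ is Lipschitz in $\V'$, and for a.e. $s$
\begin{equation}\label{velocity}
\langle\dot\rho_s,\psi\rangle\le\int|\nabla\psi|(\gamma_s)\,\ell\dd\pi\qquad\text{for all }\psi\in\V.
\end{equation}
Differentiating $\int\phi_s\dd\mu_s$ gives $\frac12W^2\le\iint\bigl(\ell|\nabla\phi_s|-\frac12|\nabla\phi_s|^2\bigr)(\gamma_s)\dd\pi\dd s$. Hence
\begin{equation}\label{speed}
|\nabla\phi_s|(\gamma_s)=\ell\qquad\text{for a.e. }(\gamma,s).
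\end{equation}

For $\chi\in\V$ and a bounded probability density $\rho$, condition \eqref{BE} implies
\begin{equation}\label{duhamel}
\begin{gathered}
\frac12\int\Gamma(\sfP_t\chi)\rho\dd\mm\le\frac12\int\Gamma(\chi)\sfP_t\rho\dd\mm-\mathcal K(\chi),\\
\mathcal K(\chi):=\int_0^t\!\!\int k\,\Gamma(\sfP_{t-r}\chi)\,\sfP_r\rho\dd\mm\dd r.
\end{gathered}
\end{equation}
When $\Delta\rho$ is bounded, this follows by differentiating $r\mapsto\int\Gamma(\sfP_{t-r}\chi)\sfP_r\rho\dd\mm$ as in \cite[Lemma 2.1]{AGS15}. Semigroup mollification gives the general case.

Fix small $\tau,\eta>0$, and let $B(r)=(r+\eta)\log(1+r/\eta)-r$. At time $s\in(0,1)$ set
\[
t=\tau g(s),\qquad v=\sfP_t\rho_s,\qquad w=\tau g'(s)B'(v),\qquad\chi=\phi_s+w.
\]
The function $\Phi(s)=\int\phi_sv\dd\mm+\tau g'(s)\int B(v)\dd\mm$ is locally Lipschitz, and $\Phi(1-)-\Phi(0+)=\frac12W^2$. Since $B''(r)=1/(r+\eta)$,
\[
\Phi'=\int v\,\partial_s\phi_s\dd\mm+\tau g''\int B(v)\dd\mm+\langle\dot\rho_s,\sfP_t\chi\rangle-\int(v+\eta)\Gamma(\chi,w)\dd\mm.
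\]
Using \eqref{velocity}, Young's inequality and \eqref{duhamel} with $\rho=\rho_s$, we obtain
\[
\Phi'\le\tfrac12W^2+\tau g''\int B(v)\dd\mm-\mathcal K(\chi)-\frac12\int v\,\Gamma(w)\dd\mm+\frac\eta4\cE(\phi_s).
\]
The gradient estimate in (R1) gives, for $0<\delta\le1$,
\[
|\mathcal K(\chi)-\mathcal K(\phi_s)|\le C\tau\Bigl(\delta+\frac1\delta\int v\,\Gamma(w)\dd\mm\Bigr).
\]
Take $\delta=2C\tau$ and integrate in $s$. With a constant $C'$ independent of $\tau$ and $\eta$,
\begin{equation}\label{prelimit}
\int_0^1\mathcal K(\phi_s)\dd s\le\tau\int_0^1g''\int B(v)\dd\mm\dd s+C'(\tau^2+\eta).
\end{equation}

As $\eta\downarrow0$, the quantity $\int B(v)\dd\mm+1+\log\eta$ decreases to $\Ent(\sfH_t\mu_s)$. The added constant is immaterial because $\int g''=0$. These entropies are uniformly bounded, and they converge to $\Ent(\mu_s)$ as $\tau\downarrow0$. Also, $\mathcal K(\phi_s)/\tau$ is bounded and converges to $g(s)\int k\,\Gamma(\phi_s)\dd\mu_s$, because $\sfP_r\phi_s\to\phi_s$ in $\V$ and $\sfP_r\rho_s\to\rho_s$ boundedly in measure. Thus \eqref{prelimit} and \eqref{speed} give \eqref{weakconv}.
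\end{proof}

\begin{corollary}\label{BEtoS}
$\BE(k,\infty)$ implies $\Seg(k)$. In particular, $\Seg(K)$ holds.
\end{corollary}

\begin{proof}
Let $P$ be diffuse with common domain $(a,b)$, and fix $0<h<b-a$. For the translation plan with $r\in(a,b-h)$ we have $y_\lambda=\log\sigma(\zeta(r+\lambda h))$. Apply \eqref{weakconv} to all normalized restrictions of the summands given by Proposition \ref{quad}. For each $g$ this yields
\[
\int_0^1g''y_\lambda\dd\lambda\ge h^2\int_0^1g\,k(\zeta(r+\lambda h))\dd\lambda\qquad\text{for a.e. }(\zeta,r).
\]
A countable dense family of functions $g$ shows that $\log\sigma\circ\zeta$ is $(k\circ\zeta)$-convex on $(r,r+h)$ for a.e. $r$. These intervals cover $(a,b)$.
\end{proof}

\section{Optimal transport with cost $\sfd^p$}\label{sec4}

In this section $1<p<\infty$ and $c(r)=r^p/p$. For measures of equal mass with bounded supports, there are bounded Lipschitz functions $\phi_0,\phi_1$ on $X$ such that
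\begin{equation}\label{dual}
\phi_1(z)-\phi_0(x)\le c(\sfd(x,z))\qquad\text{for all }x,z,
\end{equation}
with equality almost everywhere for every optimal coupling. To see this, apply Kantorovich duality to $c(\sfd\wedge D)$, where $D$ is the diameter of the union of the supports.

\subsection{Existence of absolutely continuous interpolations}

\begin{theorem}\label{exist}
Any two absolutely continuous probability measures with bounded supports are joined by a $p$-optimal plan with $\mu_t\ll\mm$ for every $t$.
\end{theorem}

\begin{proof}
An optimal coupling is the sum of its diagonal part and countably many pieces, each having bounded marginal densities and distances bounded away from zero. The diagonal part is represented by constant curves. Replacing every other piece by a $p$-optimal plan with the same marginals preserves the total cost. We may thus assume that an optimal coupling $\Pi$ is concentrated on $\{\sfd\ge\ell_0\}$, with $\ell_0>0$, and that its marginal densities are bounded. The constants below do not depend on the small parameter $\delta$.

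\emph{Step 1: quadratic transport of cells.} Let $\Pi^{ij}$ be the restriction of $\Pi$ to the cell
\[
\{i\delta\le\phi_0<(i+1)\delta\}\times\{j\delta\le\phi_1<(j+1)\delta\}.
\]
Let $\pi^{ij}$ be the $2$-optimal plan between the marginals of $\Pi^{ij}$, and put $\pi^\delta=\sum\pi^{ij}$. By \eqref{pointK}, all time marginals of all the plans $\pi^{ij}$ have density at most $C$.

Write $b(x,z)=\phi_1(z)-\phi_0(x)$. On a cell charged by $\Pi$, the function $b$ is at least $c(\ell_0)/2$ and has oscillation at most $2\delta$. Put $\Theta=(c^{-1})^2$. On such a cell $\sfd^2\ge\Theta(b)$, with equality $\Pi^{ij}$-a.e. Moreover, $\Theta(b)$ differs from an affine function of $b$ by at most $C\delta^2$. The integral of that affine function depends only on the marginals. Quadratic optimality therefore gives
\[
\int\bigl(\ell^2-\Theta(b(\gamma_0,\gamma_1))\bigr)\dd\pi^{ij}\le C\delta^2\,\Pi^{ij}(X\times X).
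\]
The lengths of these curves lie in a fixed interval $[\ell_1,D]$, where $c(\ell_1)=c(\ell_0)/2$. Since $r\mapsto c(\sqrt r)$ is Lipschitz on $[\ell_1^2,D^2]$, the nonnegative excess $E(\gamma)=c(\ell)-b(\gamma_0,\gamma_1)$ satisfies
\begin{equation}\label{excess}
\int E\dd\pi^\delta\le C\delta^2.
\end{equation}

\emph{Step 2: bounded overlap.} Fix $R>0$ and $t\in(0,1)$. Let $\gamma,\gamma'$ be curves from the cells $(i,j),(i',j')$, with lengths $\ell,\ell'$ and excess at most $R\delta^2$. Suppose that $\gamma_t=\gamma'_t$. By \eqref{dual},
\begin{equation}\label{cross}
\begin{aligned}
\phi_1(\gamma_1')-\phi_0(\gamma_0)&\le c(t\ell+(1-t)\ell'),\\
\phi_1(\gamma_1)-\phi_0(\gamma_0')&\le c(t\ell'+(1-t)\ell).
\end{aligned}
\end{equation}
The left sides add up to at least $c(\ell)+c(\ell')-2R\delta^2$. Uniform convexity of $c$ on $[\ell_1,D]$ gives $t(1-t)(\ell-\ell')^2\le CR\delta^2$. Taken separately, the inequalities \eqref{cross} give
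\[
|\phi_0(\gamma_0)-\phi_0(\gamma_0')|\le R\delta^2+C|\ell-\ell'|.
\]
Since $\phi_1(\gamma_1)=\phi_0(\gamma_0)+c(\ell)-E(\gamma)$, we conclude that $|i-i'|+|j-j'|\le C_{t,R}$.

Thus, at time $t$, each point receives curves with $E\le R\delta^2$ from a bounded number of cells. By \eqref{excess}, the remaining curves have mass at most $C/R$. Hence
\begin{equation}\label{ui}
(e_t)_\sharp\pi^\delta(A)\le C_{t,R}\,\mm(A)+C/R\qquad\text{for every Borel set }A.
\end{equation}

\emph{Step 3: the limit.} All curves lie in a fixed ball, which has finite measure. By \eqref{ui}, the marginals of $\pi^\delta$ are tight at every time. The curves are equi-Lipschitz, so the plans $\pi^\delta$ are tight. A limit point as $\delta\downarrow0$ has the prescribed endpoint marginals. It is $p$-optimal by \eqref{excess}, and its marginals are absolutely continuous by \eqref{ui}.
\end{proof}

The rest of this section proves the following pointwise statement.

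\begin{theorem}\label{point}
Assume $\Seg(k)$. Let $\pi$ be a bounded $p$-optimal plan with $\mu_t\ll\mm$ for all $t$. For $\pi$-a.e. $\gamma$, the function $t\mapsto y_t$ is $\ell^2k(\gamma_t)$-convex on $(0,1)$, and its continuous representative satisfies $y_{0+}\le y_0$ and $y_{1-}\le y_1$.
\end{theorem}

\subsection{Time derivatives of the potentials}

For $0<t\le1$ put
\[
\phi_t(x)=\inf_z\bigl\{\phi_0(z)+t\,c(\sfd(z,x)/t)\bigr\}.
\]
This may increase $\phi_1$, but \eqref{dual} and its equality case remain valid. The functions $\phi_t$ are continuous, and convexity of $c$ gives
\begin{equation}\label{HL}
\phi_t(z)-\phi_s(x)\le(t-s)\,c\Bigl(\frac{\sfd(x,z)}{t-s}\Bigr)\qquad(0\le s<t\le1).
\end{equation}
The plan $\pi$ is concentrated on the closed set $\mathcal G$ of geodesics satisfying
\[
\phi_t(\gamma_t)=\phi_0(\gamma_0)+t\,c(\ell)\qquad\text{for all }t.
\]

Fix $x$, and write $f_x(t)=\phi_t(x)$. This is a concave function of $t^{1-p}$. Hence $f_x'$ exists outside a countable set. At almost every time it is differentiable, and $f_x$ has the corresponding second order expansion. We call such times \emph{regular} for $x$.

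If $\gamma\in\mathcal G$, $0<t<1$ and $x=\gamma_t$, then \eqref{HL} gives
\[
\phi_1(\gamma_1)-(1-r)\,c\Bigl(\frac{(1-t)\ell}{1-r}\Bigr)\le f_x(r)\le\phi_0(\gamma_0)+r\,c\Bigl(\frac{t\ell}r\Bigr),
\]
with equalities at $r=t$. Consequently
\begin{equation}\label{first}
f_x'(t)=-\tfrac{p-1}p\,\ell^p.
\end{equation}
In particular, $\ell=\ell_x(t)$ is determined by $(x,t)$. Restricting $\pi$ according to length thus leaves $y_t$ unchanged for $0<t<1$, and can only decrease $y_0$ and $y_1$. For constant curves Theorem \ref{point} is now immediate. We may therefore assume that $\ell\ge\ell_0>0$, and we restrict $\mathcal G$ accordingly.

Let $T_x$ be the set of regular times $t\in(0,1)$ with $x\in e_t(\mathcal G)$. For $t\in T_x$ define $h=h_x(t)$ by $f_x''(t)=(p-1)\ell^ph$. The two barriers above and \eqref{first} give
\begin{equation}\label{hbound}
-\frac1{1-t}\le h\le\frac1t,\qquad\ell_x'(t)=-\ell h.
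\end{equation}
Under $\pi\otimes\Leb$, the pair $(\gamma_t,t)$ has law $\rho_t(x)\dd\mm(x)\dd t$. Hence $t\in T_{\gamma_t}$ for a.e. $(\gamma,t)$. Along a given geodesic we write $h(t)=h_{\gamma_t}(t)$.

For fixed $s\in(0,1)$ define
\[
L(t)=\frac1{1+(s-t)h(t)}.
\]
By \eqref{hbound}, $L(t)$ lies between $t/s$ and $(1-t)/(1-s)$. It is positive, and it tends to $1$ as $t\to s$.

\begin{lemma}\label{longitudinal}
Let $\gamma\in\mathcal G$ and $t_0<s<t_1$, with $t_i\in T_{\gamma_{t_i}}$. If $\lambda=(s-t_0)/(t_1-t_0)$, then $(1-\lambda)L(t_0)+\lambda L(t_1)\le1$.
\end{lemma}

\begin{proof}
Apply \eqref{HL} to the fixed points $\gamma_{t_0},\gamma_{t_1}$ at the times $t_0+\eps r_0$, $t_1+\eps r_1$. The two sides agree to first order in $\eps$. Comparing the second order terms gives
\[
(t_1-t_0)\bigl(h(t_1)r_1^2-h(t_0)r_0^2\bigr)\le(r_1-r_0)^2.
\]
Choose $r_i=L_i:=L(t_i)$. By the definition of $L$, the inequality becomes
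\[
\frac{L_1^2-L_1}{1-\lambda}+\frac{L_0^2-L_0}{\lambda}\le(L_1-L_0)^2.
\]
After multiplication by $\lambda(1-\lambda)$, it says that $\bar L^2\le\bar L$ for $\bar L=(1-\lambda)L_0+\lambda L_1$.
\end{proof}

\subsection{Convexity at interior times}

We use the area formula in the following form. If a real function $A$ has a nonzero derivative along a measurable set $T\subset\R$ at every point of $T$, then the image of $w\Leb|_T$ under $A$ is absolutely continuous, with density $\sum_{t\in T,\,A(t)=a}w(t)/|A'(t)|$.

\begin{lemma}\label{slicing}
Fix $s\in(0,1)$. For $\pi$-a.e. $\gamma$, the function $U(t)=y_t+\log L(t)$ is $\ell^2k(\gamma_t)$-convex on $(0,1)$.
\end{lemma}

\begin{proof}
Put $a(\gamma)=\phi_s(\gamma_s)$ and $\mathcal G_a=\{\gamma\in\mathcal G:a(\gamma)=a\}$. Since $X$ is a length space, the signed distance
\[
u_a=\sfd(\cdot,\{\phi_s\le a\})-\sfd(\cdot,\{\phi_s\ge a\})
\]
is $1$-Lipschitz. For $\gamma\in\mathcal G_a$ we have $\phi_t(\gamma_t)=a+(t-s)c(\ell)$, and \eqref{HL} gives $u_a(\gamma_t)=(t-s)\ell$. In arclength, $\gamma$ is therefore a $u_a$-segment with domain $(-s\ell,(1-s)\ell)$.

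Suppose that $\gamma,\gamma'\in\mathcal G_a$ and $\gamma_t=\gamma'_{t'}$. Then $(t-s)\ell=(t'-s)\ell'$, so
\[
\sfd(\gamma_0,\gamma_1')\le t\ell+(1-t')\ell'=s\ell+(1-s)\ell'.
\]
On the other hand, $\phi_1(\gamma_1')-\phi_0(\gamma_0)=s\,c(\ell)+(1-s)c(\ell')$. Strict convexity and \eqref{dual} force
\begin{equation}\label{meet}
\ell=\ell'\qquad\text{and}\qquad t=t'.
\end{equation}

If $x=\gamma_t$, then \eqref{first} shows that $a(\gamma)=A_x(t)$, where
\[
A_x(t)=f_x(t)+\frac{t-s}{p-1}f_x'(t).
\]
By \eqref{meet}, $A_x$ is injective on $T_x$. Its derivative there is
\[
A_x'(t)=-\ell^p\bigl(1+(s-t)h\bigr)=-\ell^p/L.
\]
Apply the area formula for each fixed $x$. It shows that the image of $\ell\,\pi\otimes\Leb$ under $(\gamma,t)\mapsto(a(\gamma),\gamma_t)$ has the form $\sigma(a,x)\dd a\dd\mm(x)$, with
\begin{equation}\label{change}
\sigma(a(\gamma),\gamma_t)=\ell^{1-p}\rho_t(\gamma_t)L(t)\qquad\text{for a.e. }(\gamma,t).
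\end{equation}

In particular, the law of $a(\gamma)$ is absolutely continuous. We can thus write $\pi=\int\pi_a\dd a$, with $\pi_a$ finite and concentrated on $\mathcal G_a$. Uniqueness of disintegration gives, for a.e. $a$,
\[
\int\!\!\int_0^1\delta_{\gamma_t}\,\ell\dd t\dd\pi_a(\gamma)=\sigma(a,\cdot)\,\mm.
\]
So $\pi_a$ is a diffuse measure on $u_a$-segments. By \eqref{meet}, the domain of a segment is determined by any of its points. Condition $\Seg(k)$, Remark \ref{domains} and \eqref{change} prove the lemma.
\end{proof}

We can now prove the first assertion of Theorem \ref{point}. By Lemma \ref{slicing} and the bounds on $L$, the function $y$ is locally essentially bounded, and its essential limit at $s$ is the value $U(s)$ of the continuous representative of $U$. By Lemma \ref{longitudinal} and concavity of the logarithm,
\[
(1-\lambda)U(t_0)+\lambda U(t_1)\le(1-\lambda)y_{t_0}+\lambda y_{t_1}\qquad\text{for a.e. }t_0<s<t_1.
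\]
Inequality \eqref{three} for $U$ therefore implies \eqref{three} for $y$, with $y(s)$ replaced by the essential limit of $y$ at $s$. By Fubini's theorem, for a.e. $\gamma$ this holds for a.e. $s$. At Lebesgue points the essential limit equals $y_s$. Hence $y$ is $\ell^2k(\gamma_t)$-convex.

\subsection{The endpoints}

It remains to prove $y_{0+}\le y_0$; the other inequality follows by reversing the plan. We compare the initial parts of the curves with a quadratic transport.

For $\eta>0$ put $\theta=\eta\ell^{p-2}$. We claim that the pairs $(\gamma_0,\gamma_\theta)$ form a $\sfd^2$-cyclically monotone set for all $\eta\le\eta_0$, if $\eta_0$ is small enough. Let $\gamma,\gamma'\in\mathcal G$ lie in the ball carrying $\pi$, and put $r=\sfd(\gamma'_0,\gamma_\theta)$. By \eqref{dual},
\[
\phi_0(\gamma'_0)+\frac{r^2}{2\eta}\ge\phi_0(\gamma_0)+c(\ell)-c\bigl(r+(1-\theta)\ell\bigr)+\frac{r^2}{2\eta}.
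\]
Here $r$ is bounded and $\ell\ge\ell_0$. For small $\eta$ the right side is therefore convex in $r$ on the relevant range, and its derivative vanishes at $r=\theta\ell$. So it is at least $\phi_0(\gamma_0)+\sfd^2(\gamma_0,\gamma_\theta)/(2\eta)$. Summing over a cycle proves the claim.

Next we compute the law of $(\gamma_\theta,\eta)$ under $\pi\otimes\Leb|_{(0,\eta_0)}$. Along each geodesic, the substitution $t=\theta$ gives $\mathrm d\eta=\ell^{2-p}\,\mathrm dt$. At a fixed point $x$ we have $\eta=t\,\ell_x(t)^{2-p}$, whose derivative in $t$ is
\[
\ell^{2-p}\bigl(1+(p-2)th\bigr).
\]
By \eqref{hbound}, after decreasing $\eta_0$, the last factor is positive and at most $1+|p-2|$. The area formula shows that the law in question has a density $\hat\rho_\eta(x)$, and that
\begin{equation}\label{reparam}
\hat\rho_\eta(\gamma_t)\ge\frac{\rho_t(\gamma_t)}{1+(p-2)th(t)}\qquad\text{for a.e. }(\gamma,\eta),\quad t=\eta\ell^{p-2}.
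\end{equation}
Choose $\eta_1<\eta_0$ for which the law of $\gamma_{\eta_1\ell^{p-2}}$ is absolutely continuous. Proposition \ref{quad} applies to the curves $\lambda\mapsto\gamma_{\lambda\eta_1\ell^{p-2}}$. From \eqref{pointK} and \eqref{reparam} we obtain, for a.e. $\gamma$,
\begin{equation}\label{endbound}
\operatorname*{ess\,lim\,sup}_{t\downarrow0}\Bigl(y_t-\log\bigl(1+(p-2)th(t)\bigr)\Bigr)\le y_0.
\end{equation}

In particular, $y_t$ is bounded from above near $0$. For $s=\frac12$, the function $U=y+\log L$ is bounded from below by Lemma \ref{slicing}. Hence $1/L(t)=1+(\frac12-t)h(t)$ is essentially bounded near $0$. Together with \eqref{hbound}, this gives $th(t)\to0$ essentially. Thus \eqref{endbound} reads $y_{0+}\le y_0$, and Theorem \ref{point} is proved. \qed

\section{Proof of the equivalence result}\label{sec5}

We show that each condition in Theorem \ref{equiv} is equivalent to $\Seg(k)$.

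\subsection{Convexity of the entropy}

\begin{proposition}\label{StoCD}
$\Seg(k)$ implies $\CD_p(k,\infty)$ for every $p\in[1,\infty]$.
\end{proposition}

\begin{proof}
For $1<p<\infty$, take the plan $\pi_p$ given by Theorem \ref{exist}. Theorem \ref{point} yields
\begin{equation}\label{pointk}
y_t\le(1-t)y_0+ty_1-\ell^2\int_0^1G(s,t)k(\gamma_s)\dd s\qquad\text{for a.e. }(\gamma,t).
\end{equation}
Integration gives \eqref{CD} for a.e. $t$, and lower semicontinuity gives it for all $t$.

The plans $\pi_p$ lie in a common ball, and their marginals have uniformly bounded entropy. They are therefore tight. A limit point as $p\downarrow1$ is $1$-optimal, because $\int\ell\dd\pi_p\le W_p\to W_1$. A limit point as $p\uparrow\infty$ is $\infty$-optimal, because $\|\ell\|_{L^r(\pi_p)}\le W_\infty$ for $r\le p$. Since the densities are equi-integrable, $k$ can be replaced by a bounded continuous function in the last term of \eqref{CD}, with an error that is uniformly small. So that term converges, and \eqref{CD} passes to the limit.
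\end{proof}

\subsection{Localization}

We construct the needles from a transport plan, rather than from all the rays of the potential.

\begin{proposition}\label{StoLoc}
$\Seg(k)$ implies $\Loc(k)$. Moreover, some $W_1$-optimal coupling of $f^-\mm$ and $f^+\mm$ is concentrated on $\{(x,z):Z(x)=Z(z)\}$.
\end{proposition}

\begin{proof}
Normalize $f$ so that $\int f^+\dd\mm=1$. Split a $W_1$-optimal coupling of $f^-\mm$ and $f^+\mm$ into countably many pieces with bounded supports and bounded marginal densities. Replace each piece by a plan given by $\CD_1(k,\infty)$, and let $\pi$ be the sum. This plan is $1$-optimal and satisfies the hypothesis of Lemma \ref{lusin}. Its curves are nonconstant, and $u(\gamma_1)-u(\gamma_0)=\ell$. In arclength they define a diffuse probability measure $P$ on $\mathcal S_u$.

\emph{Step 1: chaining the segments.} Let $\mathbf P$ be the law of $(\zeta,x)$, where $\zeta$ has law $P$ and $x$ is uniformly distributed on $\zeta$. The law of $x$ is equivalent to $\mm|_T$ for a Borel set $T$. Using the two conditional distributions of $\mathbf P$ alternately, construct a stationary Markov sequence
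\[
\dots,\ \zeta_0,\ x_0,\ \zeta_1,\ x_1,\ \zeta_2,\ \dots
\]
in which all the pairs $(\zeta_n,x_n)$ and $(\zeta_{n+1},x_n)$ have law $\mathbf P$.

By Lemma \ref{branch}(i), both $\zeta_n$ and $\zeta_{n+1}$ take the value $S_h(x_n)$ at $u(x_n)+h$, for every rational $h$ for which they are defined there. So they agree on their common domain, an open interval containing $u(x_n)$. A finite union of the $\zeta_n$, when it is a segment, has a diffuse law. Induction with Lemma \ref{branch}(ii) therefore shows that, almost surely, all the $\zeta_n$ are restrictions of one $u$-segment $\zeta_*$, whose domain is $\bigcup_nI_{\zeta_n}$.

\emph{Step 2: the needle is determined by a point.} By stationarity, the law of $\sup_{n\ge j}\sup I_{\zeta_n}$ does not depend on $j$. These variables are monotone in $j$, so they coincide almost surely. The same reasoning applies to the infima, and to the indices $n\le j$. Hence $\zeta_*$ is a function of $(\zeta_n)_{n\ge1}$, and also a function of $(\zeta_n)_{n\le0}$.

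These two sequences are conditionally independent given $x_0$. Thus $\zeta_*=Z(x_0)$ almost surely for a Borel map $Z:T\to\mathcal S_u$, and by stationarity $\zeta_*=Z(x_n)$ for every $n$. Given $\zeta_n$, the point $x_n$ is uniform on $\zeta_n$ and independent of $x_{n-1}$. It follows that, almost surely,
\begin{equation}\label{constant}
Z(\zeta_n(r))=\zeta_*\qquad\text{for every $n$ and a.e. }r\in I_{\zeta_n}.
\end{equation}

\emph{Step 3: the decomposition.} Let $\qq$ be the law of $\zeta_*$. The measures \eqref{sweep} associated with $P$ and $\qq$ have the same null sets. So $\qq$ is diffuse, and its density $\sigma$ is positive precisely on $T$, up to a null set. By \eqref{constant}, $Z(\zeta(r))=\zeta$ for $\qq\otimes\Leb$-a.e. $(\zeta,r)$. Setting $V_\zeta=\log\sigma\circ\zeta$, we obtain the disintegration in (L1). Condition $\Seg(k)$ and Remark \ref{domains} give (L3).

Embed $\mathcal S_u$ measurably in a separable metric space, and extend $Z$ outside $T$ by an isolated value. By \eqref{constant}, for $\pi$-a.e. $\gamma$ the map $t\mapsto Z(\gamma_t)$ is a.e. equal to a single segment. Lemma \ref{lusin} gives $\gamma_0,\gamma_1\in T$ and $Z(\gamma_0)=Z(\gamma_1)$ almost surely. Hence $f=0$ a.e. outside $T$, and $Z_\sharp(f^-\mm)=Z_\sharp(f^+\mm)$. This completes (L1) and proves (L2) and the last assertion.
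\end{proof}

\subsection{From transport and needles back to segments}

\begin{proposition}\label{toS}
If $\Loc(k)$ holds, or if $\CD_p(k,\infty)$ holds for some $p\in[1,\infty]$, then $\Seg(k)$ holds.
\end{proposition}

\begin{proof}
Let $P$ be diffuse with common bounded domain $I$, and let $F$ and $V_\zeta$ be as in \eqref{disint}. By $\Seg(K)$ we may take $V_\zeta$ locally Lipschitz. Fix $a<b$ in $I$, and put $a_t=(1-t)a+tb$. Restrict $P$ to any set of positive measure on which the segments lie in a fixed ball and the $V_\zeta$ are uniformly bounded and uniformly Lipschitz near $[a,b]$. Normalize $P$ to be a probability measure; this adds a constant to $V_\zeta$.

For small $\delta>0$, let $\mu_0,\mu_1$ be the laws of $\zeta(a+r)$ and $\zeta(b+r)$, with $r$ uniform in $(0,\delta)$. Then
\begin{equation}\label{slabends}
\Ent(\mu_i)=\int V_\zeta(a_i)\dd P-\log\delta+O(\delta)\qquad(i=0,1),
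\end{equation}
and $W_p(\mu_0,\mu_1)=b-a=\int u\dd(\mu_1-\mu_0)$ for every $p$.

Under either hypothesis, there is a plan $\pi$ from $\mu_0$ to $\mu_1$ that satisfies \eqref{CD} and $u(\gamma_1)-u(\gamma_0)=\ell$. Under $\CD_p(k,\infty)$, this follows from $\int\ell\dd\pi\le W_p$. Under $\Loc(k)$, localize $f=\rho_1-\rho_0$ with the maximizer $u$, and use the increasing rearrangement from $\rho_0\mm_\zeta$ to $\rho_1\mm_\zeta$ on each needle. On a needle, \eqref{CD} follows from (L3) and the fact that the one-dimensional Jacobian is affine in time. We then integrate over the needles using (L1).

The curves of $\pi$ define a diffuse measure $P'$ on $u$-segments with domains contained in $I$. Apply Lemma \ref{branch}(i) to $P+P'$. For a.e. $(\gamma,t)$ with $\sigma(\gamma_t)>0$, it shows that $\gamma$ is a piece of the segment $F(\gamma_t)$. Let $t\downarrow0$ and use Lemma \ref{lusin}, with the uniform distance on segments and an isolated value of $F$ on $\{\sigma=0\}$. We find that $\gamma$ is almost surely a piece of $F(\gamma_0)$, whose law is $P$.

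For a.e. $t$, it follows that $F_\sharp\mu_t=P$. Also, $\mu_t$ is concentrated on $\{a_t<u<a_t+\delta\}$. Jensen's inequality on each segment in \eqref{disint} gives
\[
\Ent(\mu_t)\ge\int V_\zeta(a_t)\dd P-\log\delta-O(\delta).
\]
Changing variables to $r=u(\gamma_s)$, and using that $G$ is Lipschitz and $k$ is bounded, we also get
\[
\iint G(s,t)k(\gamma_s)\ell^2\dd s\dd\pi=(b-a)^2\iint G(s,t)k(\zeta(a_s))\dd s\dd P+O(\delta).
\]
Insert these relations and \eqref{slabends} into \eqref{CD}, and let $\delta\downarrow0$ along a sequence. We obtain the $P$-integral of \eqref{three} for $V_\zeta$ at the points $a<a_t<b$, first for a.e. $t$ and then for all $t$ by continuity. The restriction of $P$ was arbitrary, so the inequality holds $P$-a.e. Taking $a,b,t$ rational proves $\Seg(k)$.
\end{proof}

\subsection{Recovering the Bakry--\'Emery inequality}

As in \cite{Sturm15,BHS}, we pass through a differential contraction estimate. We then test it on absolutely continuous measures, so that only the equivalence class of $k$ matters.

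\begin{proposition}\label{StoBE}
$\Seg(k)$ implies $\BE(k,\infty)$.
\end{proposition}

\begin{proof}
\emph{Step 1: contraction.} Let $\mu_0,\mu_1\in\mathscr P_2(X)$ have finite entropy, and let $\pi$ be their $2$-optimal plan. By Proposition \ref{quad}, inequality \eqref{pointk} extends from the bounded restrictions of $\pi$ to $\pi$ itself. So \eqref{CD} holds. For $0<s<\frac12$,
\[
W_2^2(\sfH_t\mu_0,\sfH_t\mu_1)\le\frac{W_2^2(\sfH_t\mu_0,\mu_s)}s+\frac{W_2^2(\mu_s,\mu_{1-s})}{1-2s}+\frac{W_2^2(\mu_{1-s},\sfH_t\mu_1)}s,
\]
with equality at $t=0$. Differentiate by (R1), use \eqref{CD} at the times $s$ and $1-s$, and let $s\downarrow0$. Since $(G(\cdot,s)+G(\cdot,1-s))/s\to1$ boundedly, we obtain
\begin{equation}\label{contract}
\frac{\mathrm d^+}{\mathrm dt}\Big|_{t=0}W_2^2(\sfH_t\mu_0,\sfH_t\mu_1)\le-2\iint k(\gamma_s)\ell^2\dd s\dd\pi.
\end{equation}

\emph{Step 2: linearization.} Let $\psi$ be as in (R4), and let $\mu=\rho\mm$ be a probability measure with $\rho$ Lipschitz and of bounded support. Fix $t\in(0,1)$. Apply (R3) to $f=\sfP_t\psi$, obtaining $\nu^\eps$ and $A=\int\Gamma(\sfP_t\psi)\dd\mu$. For $0\le r\le t$, let $\pi_r$ be the $2$-optimal plan from $\sfH_r\mu$ to $\sfH_r\nu^\eps$. Put
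\[
\psi_r=\sfP_{t-r}\psi,\qquad D_r=\eps^{-2}W_2^2(\sfH_r\mu,\sfH_r\nu^\eps)\le e^{-2Kr}(A+o(1)).
\]
As $\eps\downarrow0$, each time marginal of $\pi_r$ converges to $\sfH_r\mu$ in $W_2$, with bounded entropy. By (R1), it converges against every bounded Borel function.

By the last assertion of Proposition \ref{quad}, the bounded function $|\nabla\psi_r|$ is an upper gradient along $\pi_r$. Since $\sfP_r\psi_r=\sfP_t\psi$,
\[
A+o(1)=\frac1\eps\int\bigl(\psi_r(\gamma_1)-\psi_r(\gamma_0)\bigr)\dd\pi_r\le\iint|\nabla\psi_r|(\gamma_s)\frac\ell\eps\dd s\dd\pi_r.
\]
Consequently
\begin{equation}\label{defect}
0\le\iint\Bigl(\frac\ell\eps-|\nabla\psi_r|(\gamma_s)\Bigr)^2\dd s\dd\pi_r\le D_r+\int\Gamma(\psi_r)\sfP_r\rho\dd\mm-2A+o(1).
\end{equation}
The upper limit of the right side as $\eps\downarrow0$ tends to zero with $t$, uniformly in $r\le t$. Therefore, for some $\omega(t)\to0$,
\[
\liminf_{\eps\downarrow0}\frac1{\eps^2}\iint k(\gamma_s)\ell^2\dd s\dd\pi_r\ge\int k\,\Gamma(\psi)\dd\mu-\omega(t).
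\]

The function $r\mapsto D_r$ is continuous on $[0,t]$ and locally Lipschitz for $r>0$. By \eqref{contract}, its derivative is bounded from above uniformly in $\eps$. Fatou's lemma gives
\[
\limsup_{\eps\downarrow0}D_t\le A-2t\int k\,\Gamma(\psi)\dd\mu+2t\,\omega(t).
\]
Combining this with \eqref{defect} at $r=t$, we find
\[
\int\Gamma(\sfP_t\psi)\rho\dd\mm\le\int\Gamma(\psi)\sfP_t\rho\dd\mm-2t\int k\,\Gamma(\psi)\rho\dd\mm+o(t).
\]

\emph{Step 3: conclusion.} Since $\rho$, $\Gamma(\psi)$ and $\Delta\psi$ belong to $\V$, differentiation at $t=0$ yields
\[
-\frac12\cE(\Gamma(\psi),\rho)-\int\Gamma(\psi,\Delta\psi)\rho\dd\mm\ge\int k\,\Gamma(\psi)\rho\dd\mm.
\]
By density this holds for every nonnegative $\rho\in\V$, which gives \eqref{BE} for $f=\psi$. For a general $f$ with $\Delta f\in\V$, take $\psi=\sfP_\delta((-n)\vee f\wedge n)$, and let first $n\to\infty$ and then $\delta\downarrow0$.
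\end{proof}

Corollary \ref{BEtoS} and Propositions \ref{StoCD}--\ref{StoBE} prove Theorem \ref{equiv}, and hence Theorem \ref{main}.

\section{Applications}\label{sec6}

Both applications follow the usual reduction to one dimension \cite{Klartag,CavM,CMo}, which Proposition \ref{StoLoc} makes available in every $\RCD(K,\infty)$ space.

\subsection{The Monge problem}

\begin{theorem}
Let $\mu_0,\mu_1$ be absolutely continuous probability measures with finite first moments on an $\RCD(K,\infty)$ space. There is a Borel map $S$ with $S_\sharp\mu_0=\mu_1$ and $\int\sfd(x,S(x))\dd\mu_0=W_1(\mu_0,\mu_1)$.
\end{theorem}

\begin{proof}
We may assume $\mu_0\ne\mu_1$. Localize $f=\rho_1-\rho_0$, and let $S$ be the identity outside $T$. For a.e. $\zeta$, the measures $\rho_0\mm_\zeta$ and $\rho_1\mm_\zeta$ are nonatomic and have the same finite mass. On $Z^{-1}(\zeta)$ let $S$ be their increasing rearrangement. Its expression through distribution functions shows that $S$ is measurable, and (L1) gives $S_\sharp\mu_0=\mu_1$.

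The increasing rearrangement minimizes the cost on each needle. So $S$ is optimal among the couplings that preserve $Z$ on $T$ and fix the points outside $T$. One of these couplings is $W_1$-optimal: add the diagonal coupling of $(\rho_0\wedge\rho_1)\mm$ to the coupling in Proposition \ref{StoLoc}.
\end{proof}

\subsection{Isoperimetry under a diameter bound}

Write
\[
\mm^+(A)=\liminf_{\eps\downarrow0}\frac{\mm(A^\eps)-\mm(A)}\eps,
\]
where $A^\eps$ is the open $\eps$-neighborhood of $A$. Let $\mathcal I_{K,D}(v)$ be the infimum of $\nu^+(B)$ over all probability measures $\nu=e^{-V}\Leb$ on intervals of length at most $D$, with $V''\ge K$, and all Borel sets $B$ with $\nu(B)=v$. E.~Milman \cite{Milman} determined this profile. For $K>0$ and $D=\infty$ it is the Gaussian profile, and the corresponding inequality in $\RCD(K,\infty)$ spaces is due to Ambrosio and Mondino \cite{AM}.

\begin{theorem}
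Let $(X,\sfd,\mm)$ be an $\RCD(K,\infty)$ space with $K\in\R$, $\mm(X)=1$ and diameter at most $D<\infty$. Then every Borel set $A$ satisfies
\[
\mm^+(A)\ge\mathcal I_{K,D}(\mm(A)),
\]
and this lower bound is the best possible in terms of $K$, $D$ and $\mm(A)$.
\end{theorem}

\begin{proof}
We may assume $v=\mm(A)\in(0,1)$. Localize $f=\mathbf 1_A-v$. Since $f$ vanishes nowhere, $T$ has full measure. Almost every $\mm_\zeta$ is finite. Its normalization $\nu_\zeta$ is one of the measures defining $\mathcal I_{K,D}$, and $\nu_\zeta(A)=v$ by (L2). The needles are isometrically embedded, so Fatou's lemma gives
\[
\mm^+(A)\ge\mathcal I_{K,D}(v)\int\mm_\zeta(X)\dd\qq(\zeta)=\mathcal I_{K,D}(v).
\]
The closed weighted intervals in the definition of $\mathcal I_{K,D}$ are themselves $\RCD(K,\infty)$ spaces, so the bound cannot be improved.
\end{proof}

\end{document}
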